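\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\Omega}
\newcommand{\w}{\omega}
\newcommand{\wt}{\omega{\cdot}t}
\newcommand{\ws}{\omega{\cdot}s}
\newcommand{\lb}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ma}{\mathfrak a}
\newcommand{\mb}{\mathfrak b}
\newcommand{\mg}{\mathfrak g}
\newcommand{\mh}{\mathfrak h}
\newcommand{\ml}{\mathfrak l}
\newcommand{\mm}{\mathfrak m}
\newcommand{\mr}{\mathfrak r}
\newcommand{\muk}{\mathfrak u}
\newcommand{\n}[1]{\left\|#1\right\|}

\begin{document}
\title[Rigidity of quasiperiodic saddle-node bifurcations]
{Rigidity of quasiperiodic saddle-node bifurcations, with applications to
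critical slowing down and spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a saddle-node bifurcation of a quasiperiodic concave scalar differential equation, the attractor and the repeller may or may not merge into a smooth torus. This paper characterizes when they do, with no smallness assumption on the forcing. They merge into a $C^\infty$ torus as soon as the variational equation along one bounded solution at the bifurcation value has a solution which is bounded and bounded away from zero. This holds for any number of frequencies and without arithmetic conditions, and the converse holds for Diophantine frequencies. For almost every pair of frequencies, the smooth torus exists if and only if the Lyapunov exponent of the attractor vanishes at the square root rate of the autonomous theory. If the frequencies are Diophantine and this exponent does not tend to zero, then the minimal distance between attractor and repeller always vanishes with exponent one. The results extend to d-concave equations and to the edges of the spectral gaps of Schr\"odinger operators.
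\end{abstract}
\maketitle

\section{Introduction}
A saddle-node bifurcation of a nonautonomous scalar equation is the collision of an attractive and a repulsive hyperbolic solution. Its global diagram is well understood. Following \cite{alob,nuob,anja}, Due\~nas, N\'u\~nez and Obaya \cite{dno} have described it for concave and d-concave equations over an arbitrary compact base. The diagram does not tell what is left at the bifurcation value, nor how fast the collision takes place. The present paper studies these two questions for quasiperiodic equations, and shows that the speed of the collision decides whether its outcome is smooth.

Let $\W:=\R^d/\Z^d$ with $d\ge2$, and let $\wt:=\w+t\nu$, where the components of $\nu$ are rationally independent. We consider
\begin{equation}\label{eq:fam}
 x'=\mh(\wt,x,\lb)\,,\quad\w\in\W\,,
\end{equation}
where $\mh$ is $C^\infty$, strictly concave in $x$ and increasing in $\lb$, and we place the bifurcation at $\lb=0$. For $\lb>0$ there are two invariant tori, the graphs of a repeller $\mr_\lb$ and of an attractor $\ma_\lb$. The collision is measured by
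\begin{equation}\label{def:gDL}
 \mg_\lb:=\ma_\lb-\mr_\lb\,,\qquad \Delta(\lb):=\min_\W\mg_\lb\,,\qquad
 L(\lb):=\int_\W\mh_x(\w,\ma_\lb(\w),\lb)\,dm\,,
\end{equation}
where $m$ is the Lebesgue measure. In the autonomous case, the distance $\Delta(\lb)$ and the recovery rate $|L(\lb)|$ are of order $\sqrt\lb$. The second of these laws is the {\em critical slowing down\/} used as an early warning of critical transitions.

We call the bifurcation {\em regular\/} if the bounded orbits for $\lb=0$ fill the graph of a $C^\infty$ map. KAM theory yields this situation for Diophantine frequencies and weak forcing: see \cite{bhtb}, and \cite{kozl} for Riccati equations. Under strong forcing, $L(\lb)$ may stay away from $0$. The bifurcation is then called {\em nonsmooth}, and it creates a strange nonchaotic attractor. Fuhrmann \cite{fuhr} shows that this occurs for open sets of families, and its effect on early warnings is analyzed in \cite{refj}. Between both regimes, Kuznetsov \cite{kuzn} finds numerically that the torus becomes fractal. The regularity theory of hyperbolic invariant graphs (see \cite{star}) does not apply at $\lb=0$, where hyperbolicity is lost. To our knowledge, no criterion was available to recognize a regular bifurcation of a nonlinear equation without having a sufficiently smooth, approximately invariant torus to start with.

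Our main result, Theorem \ref{th:main}, provides one. Assume that, for $\lb=0$, just one bounded solution $x(t)$ satisfies
\begin{equation}\label{eq:neutral}
 \sup_{t\ge0}\Big|\int_0^t\mh_x(\ws,x(s),0)\,ds\Big|<\infty\,.
\end{equation}
Then, the bifurcation is regular. Condition \eqref{eq:neutral} holds if and only if the quotient $\max\mg_\lb/\min\mg_\lb$ does not tend to $\infty$. The number of frequencies and the size of the forcing are arbitrary, and no arithmetic condition is imposed. If $\nu$ is Diophantine, then \eqref{eq:neutral} is also necessary. Theorem \ref{th:general} replaces concavity by the usual nondegeneracy condition of a fold.

With two frequencies, a single observable suffices. For almost every $\nu\in\R^2$, Theorem \ref{th:two} proves that
\[
 \text{the bifurcation is regular}\iff
 \liminf_{\lb\downarrow0}\frac{|L(\lb)|}{\sqrt\lb}<\infty\iff
 \liminf_{\lb\downarrow0}\frac{\Delta(\lb)}{\sqrt\lb}>0\,.
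\]
So, the classical rate of critical slowing down occurs only when the equation can be smoothly reduced, at leading order, to the autonomous normal form. For badly approximable frequencies, the same theorem shows that an invariant curve of the return map at $\lb=0$ is either $C^\infty$ or not absolutely continuous.

We also determine the speed of the collision in the opposite regime. Theorem \ref{th:one} shows that $\Delta(\lb)=\lb^{1+o(1)}$ at {\em every\/} nonsmooth bifurcation with Diophantine frequencies. The universality of the exponent $1$ was suggested by the computations of Haro and de la Llave \cite{hall}. Bjerkl\"ov and Saprykina \cite{bjsa} and Ohlson Timoudas \cite{timo} prove an exact linear law for certain Schr\"odinger cocycles with one frequency and large coupling; see also \cite{fiti}. Our conclusion only gives the exponent, but it requires neither a perturbative regime nor any genericity condition on the forcing.

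The closest precedents of the rigidity results belong to the linear theory. Avila and Krikorian \cite{avkr} and Fayad and Krikorian \cite{fakr} obtain smooth conjugacies from $L^2$ conjugacies to rotations, for $\mathrm{SL}(2,\R)$ cocycles and under arithmetic conditions. They rely on the renormalization of circle rotations, which corresponds to $d=2$. Our results concern the parabolic case. For Schr\"odinger equations with any number of Diophantine frequencies, they provide a $C^\infty$ Bloch wave at a gap edge whenever some solution has norm bounded above and below: see Theorem \ref{th:schr}.

The proof uses neither a KAM scheme nor the renormalization of the base. We regard $-\log\lb$ as a time, in which $(\log\mg_\lb,\ma_\lb,\mr_\lb)$ obeys a closed nonlocal evolution equation. The existence of a bounded solution for $\lb=0$ bounds the coefficients of this equation uniformly in $\lb$. We deduce that the derivatives in $\w$ grow more slowly than any power of $1/\lb$ if $\log\mg_\lb$ is equicontinuous. In the Riccati case, the evolution equation is the resolvent identity for the diagonal of the Green function, a central object in \cite{jomo}. Controlling high derivatives through a low norm is the idea of continuation criteria such as \cite{bkm}. The use of interpolation and of the Denjoy--Koksma inequality follows Herman \cite{herm}. Other borrowed ideas are credited where they appear.

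Section \ref{sec:2} collects the basic properties of concave families. Section \ref{sec:3} proves the main theorem. Section \ref{sec:4} deals with nonsmooth bifurcations, and Section \ref{sec:5} with the case of two frequencies. Section \ref{sec:6} extends the results to nonconcave equations, to the d-concave diagrams of \cite{dno}, and to Schr\"odinger equations.

\section{Basic concepts and preliminary results}\label{sec:2}
Section \ref{subsec:21} fixes the notation and recalls some standard facts. Section \ref{subsec:22} states the hypotheses and derives the estimates shared by all saddle-node bifurcations.

\subsection{Quasiperiodic skewproduct flows}\label{subsec:21}
The flow $\wt=\w+t\nu$ is minimal, and $m$ is its unique invariant probability measure. For a map $u$ on $\W$, we denote by $\n u$ its supremum norm, by $u'$ its derivative along the flow, and by $\partial_eu$ its derivative in the direction $e\in\R^d$. If $u$ and $u'$ are continuous, then $\int u'\,dm=0$, $u'$ vanishes at the extrema of $u$, and mollification approximates $u$ and $u'$ uniformly. The vector $\nu$ is {\em Diophantine\/} if there exist $c,\tau>0$ with $|\langle k,\nu\rangle|\ge c\,|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. We will use the following facts.
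\begin{enumerate}[leftmargin=25pt,label=\rm{\bf f\arabic*}]
\item\label{f1} If $f$ is continuous and $\int f\,dm<0$, then $f+u'<0$ for some $u\in C^\infty(\W,\R)$. (Approximate $f$ by a trigonometric polynomial.)
\item\label{f2} If $f$ is continuous and its integrals along a semiorbit are bounded, then $f=v'$ for a continuous $v$. This is the Gottschalk--Hedlund theorem \cite{gohe}.
\item\label{f3} If $\nu$ is Diophantine, then each $f\in C^\infty(\W,\R)$ with zero mean is $v'$ for some $v\in C^\infty(\W,\R)$. Moreover, there exists $\kappa>0$ such that, for small $\rho$, each orbit segment of duration $\rho^{-\kappa}$ meets each ball of radius $\rho$. (Both assertions follow from Fourier series, applied to a bump function in the second case.)
\end{enumerate}

We write \eqref{eq:fam}$^\lb$ for the family with fixed $\lb$, and \eqref{eq:fam}$^\lb_\w$ for one of its equations. A {\em subsolution\/} is a $C^1$ function with $y'\le\mh(\wt,y,\lb)$. An {\em equilibrium\/} is a map $\mb\colon\W\to\R$ such that $t\mapsto\mb(\wt)$ is a solution for every $\w$. A {\em strict subequilibrium\/} is a map $y\colon\W\to\R$ with $y$ and $y'$ continuous and $y'(\w)<\mh(\w,y(\w),\lb)$ on $\W$. Reversing the inequality defines a {\em strict superequilibrium}.

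A bounded solution is {\em hyperbolic\/} if its variational equation has an exponential dichotomy. In this case it has a continuation which is $C^\infty$ in $(\w,\lb)$. This follows from the implicit function theorem applied to $(x,\w,\lb)\mapsto x'-\mh(\w+t\nu,x,\lb)$, where $x$ varies among the functions which are bounded on $\R$ together with their continuous derivative.

\subsection{A concave family near its bifurcation value}\label{subsec:22}
Our hypotheses are local. We take $\mh\in C^\infty(\W\times[0,1]\times[0,\lb_1],\R)$ with $\lb_1\in(0,1)$, and a {\em bounded solution\/} will be a solution $\R\to[0,1]$. The conditions are:
\begin{enumerate}[leftmargin=25pt,label=\rm{\bf s\arabic*}]
\item\label{s1} $\mh_{xx}<0$ and $\partial_\lb\mh>0$,
\item\label{s2} $\mh<0$ at $x=0$ and at $x=1$,
\item\label{s3} some equation of \eqref{eq:fam}$^0$ has a bounded solution,
\item\label{s4} $\lim_{\lb\downarrow0}\Delta(\lb)=0$.
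\end{enumerate}
Proposition \ref{prop:basic} shows that \ref{s4} makes sense under the other three. A $C^\infty$ quasiperiodic family with $\mh_{xx}<0$ in the conditions of \cite[Theorem 3.3]{dno} satisfies \ref{s1}--\ref{s4} after affine changes of $x$ and $\lb$.

The letters $c$ and $C$ stand for positive constants independent of $\w$ and $\lb$, which may change from line to line. We often omit the arguments $\w$ and $\lb$. We denote by $\mh[x,y]$ and $\mh[x,y,z]$ the divided differences of $\mh$ in the state variable. They are smooth, and there are constants with $0<c_0\le-\mh[x,y,z]\le C_0$.

Let $r<a$ be two solutions of the same equation, and let $g:=a-r$. Then,
\begin{equation}\label{eq:id1}
 \frac{g'}g=\mh[r,a]\,,\qquad \mh_x(a)=\frac{g'}g+\mh[r,a,a]\,g\,,\qquad
 \mh_x(r)=\frac{g'}g-\mh[r,r,a]\,g\,.
\end{equation}
In addition, any $C^1$ function $y=r+s\,g$ with values in $[0,1]$ satisfies
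\begin{equation}\label{eq:id2}
 \mh(y)-y'=g\,\big(\,|\mh[r,y,a]|\,g\,s\,(1-s)-s'\big)\,.
\end{equation}
Assume that $r$ and $a$ are bounded and $\inf g>0$. By \eqref{eq:id1}, $a$ is hyperbolic attractive and $r$ is hyperbolic repulsive. By \eqref{eq:id2}, a solution with $s\notin[0,1]$ leaves the strip forward or backward in time. So, {\em two uniformly separated bounded solutions are hyperbolic, and they are the least and the greatest bounded solutions}.

\begin{prop}\label{prop:basic}
Assume \ref{s1}--\ref{s3}, and let $\lb\in(0,\lb_1]$. Each equation \eqref{eq:fam}$^\lb_\w$ has a least and a greatest bounded solution, $\mr_\lb(\wt)$ and $\ma_\lb(\wt)$. With the notation \eqref{def:gDL}:
\begin{itemize}[leftmargin=22pt]
\item[\rm(i)] Each subsolution $y\colon\R\to[0,1]$ of \eqref{eq:fam}$^0_\w$ satisfies $\mr_\lb(\wt)+c\lb\le y(t)\le\ma_\lb(\wt)-c\lb$. In particular, $\Delta(\lb)\ge c\lb$.
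\item[\rm(ii)] The maps $\ma_\lb(\w)$ and $\mr_\lb(\w)$ are $C^\infty$ on $\W\times(0,\lb_1]$, and
\begin{equation}\label{eq:evol}
\begin{split}
 \frac{\partial_\lb\ma}{\mg}(\w)&=\int_{-\infty}^0\frac{\partial_\lb\mh(\ma)}{\mg}(\wt)\,
 \exp\Big(\int_t^0(\mh[\mr,\ma,\ma]\,\mg)(\ws)\,ds\Big)\,dt\,,\\
 -\frac{\partial_\lb\mr}{\mg}(\w)&=\int_0^{\infty}\frac{\partial_\lb\mh(\mr)}{\mg}(\wt)\,
 \exp\Big(\int_0^t(\mh[\mr,\mr,\ma]\,\mg)(\ws)\,ds\Big)\,dt\,.
\end{split}
\end{equation}
\item[\rm(iii)] For every $\w\in\W$ and every bounded interval $I$,
\begin{equation}\label{eq:window}
 \int_I\frac{\lb}{\mg_\lb(\wt)}\,dt\le C\,\Big(1+\int_I\mg_\lb(\wt)\,dt\Big)\,.
\end{equation}
\item[\rm(iv)] $c_0\int\mg_\lb\,dm\le-L(\lb)\le C_0\int\mg_\lb\,dm$, and
\begin{equation}\label{eq:means}
 c\,\frac d{d\lb}\int\mg_\lb\,dm\le\int\frac{dm}{\mg_\lb}\le\frac C\lb\int\mg_\lb\,dm\,.
\end{equation}
In particular, $|L(\lb)|\ge c\sqrt\lb$.
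\end{itemize}
\end{prop}
\begin{proof}
(i) By \ref{s2}, $y$ stays at a fixed positive distance from $0$ and $1$. So, for a small $c$, the functions $y\pm c\lb$ are subsolutions for $\lb$ with values in $[0,1]$. The solutions with value $1$ at time $-T$ stay above $y+c\lb$, and they decrease to the greatest bounded solution as $T\to\infty$. The least one is obtained likewise from the solutions with value $0$ at time $T$. By \ref{s3} and minimality, \eqref{eq:fam}$^0_\w$ has a bounded solution for every $\w$, and it can be taken as $y$.

(ii) By (i), both solutions are hyperbolic. Their smooth continuations are uniformly separated, and hence they are again the extreme bounded solutions. Differentiating the equation with respect to $\lb$ and using \eqref{eq:id1}, we get
\begin{equation}\label{eq:lin}
 \Big(\frac{\partial_\lb\ma}\mg\Big)'=\mh[\mr,\ma,\ma]\,\partial_\lb\ma+\frac{\partial_\lb\mh(\ma)}\mg\,,\qquad
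 \Big(\frac{\partial_\lb\mr}\mg\Big)'=-\mh[\mr,\mr,\ma]\,\partial_\lb\mr+\frac{\partial_\lb\mh(\mr)}\mg\,.
\end{equation}
The unique bounded solutions of these linear equations are given by \eqref{eq:evol}.

(iii) Let $y=\mr+s\,\mg$ be a bounded solution of \eqref{eq:fam}$^0_\w$. Then $0<s<1$ by (i), and \eqref{eq:id2} gives $c\lb/\mg\le C_0\,\mg-s'$. We integrate over $I$.

(iv) The bounds on $L$ follow by integrating \eqref{eq:id1} over $\W$, and the first inequality in \eqref{eq:means} by integrating \eqref{eq:lin}. The second one is the time average of \eqref{eq:window}. Finally, $\int\mg\,dm\int\mg^{-1}dm\ge1$.
\end{proof}

By \eqref{eq:evol}, $\ma_\lb$ increases and $\mr_\lb$ decreases with $\lb$. Their limits as $\lb\downarrow0$ are measurable equilibria $\mr_0\le\ma_0$ of \eqref{eq:fam}$^0$, which enclose all its bounded solutions. We put $\mg_0:=\ma_0-\mr_0$.

\begin{prop}\label{prop:crit}
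Assume \ref{s1}--\ref{s4}. Then \eqref{eq:fam}$^0$ has no strict subequilibrium, $\Delta(\lb)\le C\sqrt\lb$, and $\int\mh_x(\w,\mb(\w),0)\,dm=0$ for every continuous equilibrium $\mb$ of \eqref{eq:fam}$^0$.
\end{prop}
\begin{proof}
If $y$ is a strict subequilibrium, so are $y\pm\ep$ for a small $\ep>0$. Then Proposition \ref{prop:basic}(i) gives $\Delta\ge2\ep$, contradicting \ref{s4}. By \eqref{eq:id2}, $(\mr_\lb+\ma_\lb)/2$ would be a strict subequilibrium of \eqref{eq:fam}$^0$ if $\Delta(\lb)^2>C\lb$. Now let $\beta:=\mh_x(\cdot,\mb,0)$. If its mean is not zero, then \ref{f1} provides $u$ such that $\beta-u'$ does not vanish. For $y=\mb+\ep e^u$ we have $\mh(y)-y'=\ep e^u(\beta-u')+O(\ep^2)$, which is positive for a small $\ep$ of the suitable sign. This is impossible.
\end{proof}

\section{A rigidity theorem for any number of frequencies}\label{sec:3}
The main result of this section is Theorem \ref{th:main}. Proposition \ref{prop:tame} bounds the growth of the derivatives in $\w$ as $\lb$ decreases. Proposition \ref{prop:growth} shows that this growth is subpolynomial under a weak form of equicontinuity, and Proposition \ref{prop:comp} deduces this equicontinuity from the variational equation at $\lb=0$. Conditions \ref{s1}--\ref{s3} are assumed throughout the section.

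We fix a unit vector $e\in\R^d$, write $\partial:=\partial_e$, and define, for $j\ge1$,
\[
 \Psi_\lb:=(\log\mg_\lb,\ma_\lb,\mr_\lb)\,,\qquad M_j:=1+\n{\partial^j\Psi_\lb}\,,\qquad
 P_j:=\sum M_{i_1}\cdots M_{i_p}\,.
\]
The sum runs over all $p\ge2$ and $i_1,\dots,i_p\ge1$ with $i_1+\dots+i_p=j$. So, $P_j$ only involves derivatives of order less than $j$.

\begin{prop}\label{prop:tame}
There exist a constant $A$, independent of $j$, and constants $C_j$ such that
\[
 \n{\lb\,\partial_\lb\partial^j\Psi_\lb}\le A\,M_j+C_j\,P_j\quad\text{for all $j\ge1$ and $\lb\in(0,\lb_1]$}\,.
\]
\end{prop}
\begin{proof}
In this proof, $C$ does not depend on $j$. In the Fa\`a di Bruno formula for a derivative of order $j$, only one term contains the derivative of order $j$ of the inner function, and its coefficient is the first derivative of the outer function. This has two consequences. First, if $F$ is a fixed smooth function of $(\w,\ma,\mr,\lb)$, then $U:=F\pm\log\mg$ satisfies
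\begin{equation}\label{eq:R1}
 |\partial^jU|\le C M_j+C_jP_j\,.
\end{equation}
Second, if $\theta\ge1$ and $|\partial^iU|\le\theta\,(CM_i+C_iP_i)$ at a point for $1\le i\le j$, then at that point, with a new $C_j$,
\begin{equation}\label{eq:R2}
 |\partial^je^U|\le e^U\big(C\,\theta\,M_j+C_j\,\theta^jP_j\big)\,.
\end{equation}

Let $I_a:=\lb\,\partial_\lb\ma/\mg$, $U:=\log\partial_\lb\mh(\ma)-\log\mg$ and $V:=\log|\mh[\mr,\ma,\ma]|+\log\mg$. By \eqref{eq:evol},
\[
 I_a(\w)=\int_{-\infty}^0\lb\,e^{U(\wt)-\tau(t,\w)}\,dt\,,\qquad\text{where}\quad\tau(t,\w):=\int_t^0e^{V(\ws)}\,ds\,.
\]
The derivative $\partial$ commutes with the flow. Hence, \eqref{eq:R1} and \eqref{eq:R2} give $|\partial^j\tau|\le\tau\,(CM_j+C_jP_j)$. We apply \eqref{eq:R2} again, now to $U(\wt)-\tau(t,\w)$ with $\theta=1+\tau$, and obtain
\[
 |\partial^jI_a(\w)|\le\int_{-\infty}^0\frac{\lb\,e^{-\tau}}{\mg(\wt)}\,
 \big(C\,(1+\tau)\,M_j+C_j\,(1+\tau)^jP_j\big)\,dt\,.
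\]
Let us split $(-\infty,0]$ into the intervals on which $n\le\tau\le n+1$, for $n\ge0$. The integral of $\mg$ over each of them is at most $1/c_0$. By \eqref{eq:window}, that of $\lb/\mg$ is at most $C$. Summing over $n$, we get
\[
 0<I_a\le C\qquad\text{and}\qquad|\partial^jI_a|\le CM_j+C_jP_j\,.
\]
The same bounds hold for $I_r:=-\lb\,\partial_\lb\mr/\mg$. Finally,
\[
 \lb\,\partial_\lb\Psi_\lb=(I_a+I_r,\;\mg\,I_a,\;-\mg\,I_r)\,,
\]
and $\mg=e^{\log\mg}\le1$. So, the assertion follows from \eqref{eq:R2} and the Leibniz rule.
\end{proof}

We say that $(\sigma_n)_{n\ge1}$ is a {\em scale sequence\/} if there exists $\varkappa>0$ such that $\sigma_n\ge e^{-\varkappa n}$ and $\sigma_{n+1}\le\sigma_n/2$ for all $n$.

\begin{prop}\label{prop:growth}
Assume that there is a scale sequence such that
\[
 \ep_n:=\sup_{0<\lb\le\lb_1}\n{\Psi_\lb(\cdot+\sigma_ne)-\Psi_\lb}\to0\,.
\]
Then, $\n{\partial^j\Psi_\lb}=O(\lb^{-\eta})$ as $\lb\downarrow0$, for all $j\ge1$ and $\eta>0$.
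\end{prop}
\begin{proof}
We fix $k\ge2$. Taylor's formula at $\w$, evaluated at $\w+i\sigma_ne$ for $1\le i<k$, gives an invertible Vandermonde system for the quantities $\sigma_n^j\,\partial^j\Psi_\lb(\w)$ with $1\le j<k$. Therefore,
\begin{equation}\label{eq:interp}
 \sigma_n^j\n{\partial^j\Psi_\lb}\le D_k\,(\ep_n+\sigma_n^kM_k)\quad\text{for }1\le j<k\,,
\end{equation}
where $D_k$ depends only on $k$. We take $0<\delta<\min(1,1/(2D_k))$, and regard
\[
 K:=\max\big\{M_1/\delta,\;(M_2/\delta)^{1/2},\dots,(M_{k-1}/\delta)^{1/(k-1)},\;M_k^{1/k}\big\}
\]
as a continuous function of $s:=-\log\lb\ge s_1:=-\log\lb_1$. Each term of $P_k$ is at most $\delta^2K^k$. So, we can fix $\delta$ small enough to have $C_kP_k\le K^k$.

Let $J_n:=[\delta^2/(2\sigma_n),\,\delta^2/\sigma_n]$. If $K\in J_n$ and $1\le j<k$, then \eqref{eq:interp} gives
\[
 \frac{M_j}{K^j}\le\frac1K+D_k\,\ep_n\Big(\frac2{\delta^2}\Big)^j+D_k\,\delta^2<\delta\,,
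\]
provided that $n\ge n_0$ for a suitable $n_0$. Hence $K^k=M_k$ whenever $K\in J_n$ with $n\ge n_0$. The function $M_k$ is locally Lipschitz in $s$, and Proposition \ref{prop:tame} yields $dM_k/ds\le(A+1)\,M_k$ at almost all these values of $s$. Consequently, $K$ needs a time of at least $k\log2/(A+1)$ to cross $J_n$.

We enlarge $n_0$ so that $J_{n_0}$ lies above $K(s_1)$. The intervals $J_n$ are ordered and have disjoint interiors. So, if $n\ge n_0$ and $K(s)\ge\delta^2/\sigma_n$, then
\[
 s-s_1\ge(n-n_0+1)\,\frac{k\log2}{A+1}\,.
\]
Since $\sigma_n\ge e^{-\varkappa n}$, it follows that $K=O(\lb^{-B/k})$, where $B:=\varkappa(A+1)/\log2$ does not depend on $k$. Thus $M_j=O(\lb^{-Bj/k})$ for all $k\ge j$, and it suffices to take $k$ large.
\end{proof}

Now, let $\mb$ be a continuous equilibrium of \eqref{eq:fam}$^0$, and let $\beta(\w):=\mh_x(\w,\mb(\w),0)$. Each of the maps $y=\ma_\lb-\mb>0$ and $y=\mr_\lb-\mb<0$ satisfies
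\begin{equation}\label{eq:Gamma}
 (\log|y|)'=\beta+\Gamma(\w,y)\,,\qquad
 \Gamma(\w,y):=\mh[\mb,\mb,\mb+y]\,y+\lb\,\varrho+\frac{\lb\,\phi}y\,.
\end{equation}
Here the divided difference is taken at $\lb$, and
\[
 \lb\,\varrho:=\mh_x(\w,\mb,\lb)-\mh_x(\w,\mb,0)\,,\qquad
 \lb\,\phi:=\mh(\w,\mb,\lb)-\mh(\w,\mb,0)\,.
\]
So, $\varrho$ and $\phi$ are smooth functions of $(\w,\mb,\lb)$, and $\phi\ge c$.

\begin{prop}\label{prop:comp}
Let $\xi_n\to0$ in $\R^d$. Assume that there exist continuous maps $v_n$ with $v_n'=\beta(\cdot+\xi_n)-\beta$ and $\n{v_n}\to0$. Then $y(\w+\xi_n)/y(\w)\to1$ for both choices of $y$, and hence $\Psi_\lb(\w+\xi_n)-\Psi_\lb(\w)\to0$, uniformly on $\W\times(0,\lb_1]$.
\end{prop}
\begin{proof}
Let $\mu_n:=|\xi_n|+\n{\mb(\cdot+\xi_n)-\mb}\to0$. We take $n$ so large that $\mb(\w)+y(\w+\xi_n)\in[0,1]$ for all $\w$ and $\lb$, which is possible because $0<\mr_{\lb_1}<\ma_{\lb_1}<1$. Let $\w$ be a point of maximum or of minimum of $Z:=\log(y(\cdot+\xi_n)/y)-v_n$, and put $y_0:=y(\w)$ and $y_1:=y(\w+\xi_n)$. The equality $Z'(\w)=0$ reads $\Gamma(\w+\xi_n,y_1)=\Gamma(\w,y_0)$. Since $|y_1|\le1$, we get
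\[
 |\Gamma(\w,y_1)-\Gamma(\w,y_0)|=|\Gamma(\w,y_1)-\Gamma(\w+\xi_n,y_1)|\le C\mu_n\Big(|y_1|+\frac\lb{|y_1|}\Big).
\]
On the other hand, $\Gamma_y=\mh[\mb,\mb+y,\mb+y]-\lb\phi/y^2\le-c\,(1+\lb/y^2)$, and $y_0y_1>0$. So, the left-hand side is at least
\[
 c\,|y_1-y_0|\Big(1+\frac\lb{y_0y_1}\Big)\ge c\,\Big(|y_1|+\frac\lb{|y_1|}\Big)\big(1-e^{-|\log(y_1/y_0)|}\big)\,.
\]
Thus $|\log(y_1/y_0)|\le C\mu_n$ for large $n$. Since this holds at both extrema, $\n Z\le C\mu_n+\n{v_n}$, which proves the first assertion. The second one follows from $\mg_\lb=(\ma_\lb-\mb)+(\mb-\mr_\lb)$ and the continuity of $\mb$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $\mb$ be a continuous equilibrium of \eqref{eq:fam}$^0$, and assume that:
\begin{itemize}[leftmargin=22pt]
\item[\rm(1)] for each $e$ in a basis of unit vectors, there exist a scale sequence $(\sigma_n)$ and continuous maps $v_n$ with $v_n'=\beta(\cdot+\sigma_ne)-\beta$ and $\n{v_n}\to0$;
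\item[\rm(2)] $\int\mg_\lb\,dm=O(\lb^\eta)$ for some $\eta>0$.
\end{itemize}
Then, $\mb\in C^\infty(\W,\R)$.
\end{prop}
\begin{proof}
By Propositions \ref{prop:comp} and \ref{prop:growth}, $\n{\partial_e^j\ma_\lb}=O(\lb^{-\eta})$ for every $j$ and every $e$ in the basis. For each $k\in\Z^d$, one of these vectors satisfies $|\langle k,e\rangle|\ge c\,|k|$. Since $0<\ma_\lb-\mb<\mg_\lb$, the Fourier coefficients of $\mb$ satisfy
\[
 |\hat\mb(k)|\le C\lb^\eta+C_j\,|k|^{-j}\lb^{-\eta}\,.
\]
Choosing $\lb^\eta=|k|^{-j/2}$, we get $\hat\mb(k)=O(|k|^{-j/2})$ for every $j$.
\end{proof}

\begin{teor}\label{th:main}
Assume \ref{s1}--\ref{s4}. The following assertions are equivalent.
\begin{itemize}[leftmargin=22pt]
\item[\rm(a)] Some equation \eqref{eq:fam}$^0_\w$ has a solution $x\colon[0,\infty)\to[0,1]$ satisfying \eqref{eq:neutral}.
\item[\rm(b)] $\liminf_{\lb\downarrow0}\,(\max_\W\mg_\lb/\min_\W\mg_\lb)<\infty$.
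\item[\rm(c)] There exist continuous maps $\mb$ and $v$ such that $(\ma_\lb-\mb)/\sqrt\lb$ and $(\mb-\mr_\lb)/\sqrt\lb$ converge uniformly to $e^v$ as $\lb\downarrow0$.
\end{itemize}
If they hold, then the bifurcation is regular: $\mr_0=\ma_0=\mb\in C^\infty(\W,\R)$.

Conversely, if $\nu$ is Diophantine and \eqref{eq:fam}$^0$ has a $C^\infty$ equilibrium, then {\rm(a)}, {\rm(b)} and {\rm(c)} hold, and $v$ is $C^\infty$.
\end{teor}
\begin{proof}
It is clear that (c) implies (b). Assume (b), and take $\lb_n\downarrow0$ along which the quotient is at most $M$. By \ref{s4}, $\n{\mg_{\lb_n}}\to0$, and so $\ma_0=\mr_0$. By \eqref{eq:id1}, the integral of $\mh[\mr_{\lb_n},\ma_{\lb_n}]$ along any orbit segment is bounded in absolute value by $\log M$. Letting $n\to\infty$ we obtain (a).

Assume (a). The omega limit set of $(\w,x(0))$ is compact and invariant, it projects onto $\W$, and the integrals of $\mh_x$ along its orbit segments are bounded. Suppose that it contains two solutions $r<a$ over the same base orbit, and let $g:=a-r$. Since $\mh_x(r)-\mh_x(a)\ge2c_0\,g$, the function $g$ is integrable on $\R$. Then \eqref{eq:id1} shows that $\log g$ is bounded, which is a contradiction. So, this set is the graph of a continuous equilibrium $\mb$, and \ref{f2} provides a continuous $v$ with $v'=\beta$. The hypothesis of Proposition \ref{prop:comp} holds for any $\xi_n\to0$, with $v_n:=v(\cdot+\xi_n)-v$.

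Let $y$ be $\ma_\lb-\mb$ or $\mr_\lb-\mb$, and let $\zeta_\lb:=y\,e^{-v}/\sqrt\lb$. By \eqref{eq:Gamma}, $\zeta_\lb'=\zeta_\lb\,\Gamma(\w,y)$. At the extrema of $\zeta_\lb$ we have $\Gamma=0$; that is, $|\mh[\mb,\mb,\mb+y]|\,y^2=\lb\,(\phi+\varrho\,y)$. Hence $c\le|\zeta_\lb|\le C$ on $\W$ for small $\lb$, and
\begin{equation}\label{eq:zeta}
 \zeta_\lb'=\sqrt\lb\,\Big(\tfrac12\,\mh_{xx}(\w,\mb,0)\,e^v\zeta_\lb^2+\partial_\lb\mh(\w,\mb,0)\,e^{-v}\Big)+O(\lb)\,.
\end{equation}
By Proposition \ref{prop:comp}, the maps $\zeta_\lb$ are equicontinuous. By \eqref{eq:zeta}, any uniform limit $\zeta$ along a sequence $\lb\downarrow0$ is constant on the orbits, and hence on $\W$. Integrating \eqref{eq:zeta} over $\W$, we find
\[
 \zeta^2\int\tfrac12\,|\mh_{xx}(\w,\mb,0)|\,e^v\,dm=\int\partial_\lb\mh(\w,\mb,0)\,e^{-v}\,dm\,.
\]
This determines $|\zeta|$, and (c) holds after adding a constant to $v$. In addition, both hypotheses of Proposition \ref{prop:criterion} are satisfied, with $\sigma_n=2^{-n}$ and $\eta=1/2$. So, $\mb$ is $C^\infty$.

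Finally, let $\nu$ be Diophantine and let $\mb$ be a $C^\infty$ equilibrium. Proposition \ref{prop:crit} and \ref{f3} give $\beta=v'$ with $v$ smooth, and hence (a).
\end{proof}

\begin{nota}\label{rm:main}
1. The deduction of (c) and of the smoothness of $\mb$ from (a) does not use \ref{s4}.

2. If $\nu$ is Diophantine and the bifurcation is regular, then the smooth change $x=\mb+e^vz$ gives
\[
 z'=k_1\lb-k_2\,z^2+O(|z|^3+\lb|z|+\lb^2)
\]
with $k_1,k_2\colon\W\to(0,\infty)$ smooth. By \ref{f3}, a further change $z\mapsto z+\lb\,u_1(\w)+u_2(\w)\,z^2$ replaces $k_1$ and $k_2$ by their means. This is the autonomous normal form.

3. The Diophantine condition is necessary for the converse. If it fails, a lacunary Fourier series provides a smooth $\beta$ with zero mean and no continuous primitive. Then $x'=\beta(\wt)\,x-x^2+\lb$ has the smooth equilibrium $0$ at its bifurcation value $\lb=0$, but (a) does not hold.
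\end{nota}

\section{The speed of a nonsmooth collision}\label{sec:4}
In this section we assume \ref{s1}--\ref{s4}, that $\nu$ is Diophantine, and that the bifurcation is nonsmooth: $L(\lb)\not\to0$. By Proposition \ref{prop:basic}(iv), this means that $\bar g:=\int\mg_0\,dm>0$. By ergodicity, $\mg_0>0$ almost everywhere.

Proposition \ref{prop:gate} shows that attractor and repeller cannot stay close for a long time, and Theorem \ref{th:one} turns this into a bound on $\Delta$. The first step combines a subexponentially small set of phases having hyperbolic behavior with Diophantine hitting times. Jitomirskaya and Mavi \cite{jima} use this combination to bound quantum transport.

\begin{prop}\label{prop:gate}
Let $\eta>0$. If $\lb$ is small enough, then $\int_I\mg_\lb(\wt)\,dt\ge1$ for every $\w\in\W$ and every interval $I$ of length $\lb^{-\eta}$.
\end{prop}
\begin{proof}
Birkhoff's theorem, applied to $\mg_0$ and to $\mh[\mr_0,\ma_0]$, provides $\w_*$ such that $g(t):=\mg_0(\w_*{\cdot}t)>0$ satisfies
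\[
 \lim_{t\to\pm\infty}\frac1t\int_0^tg(s)\,ds=\bar g\qquad\text{and}\qquad
 \lim_{t\to\pm\infty}\frac1t\log g(t)=0\,.
\]
(The last limit is the same in both directions, and it is $0$ because $g\le1$.)

Let $s_0:=c_0/(4C_0)$ and $c_1:=c_0\,s_0(1-s_0)/2$. Since $\int_0^\infty g=\infty$, there is a $C^1$ function $s$ with $0\le s'\le c_1g$ which equals $s_0$ for $t\le0$ and $1-s_0$ for large $t$. We put $y(t):=\mr_0(\w_*{\cdot}t)+s(t)\,g(t)$. For the equation \eqref{eq:fam}$^0_{\w_*}$, the identities \eqref{eq:id2} and \eqref{eq:id1} and the bound $|\mh_{xx}|\le2C_0$ give $\mh(y)-y'\ge c_1g^2$ on $\R$, as well as
\[
 \mh_x(y)\ge\frac{g'}g+\frac{c_0}2\,g\quad\text{for }t\le0\,,\qquad
 \mh_x(y)\le\frac{g'}g-\frac{c_0}2\,g\quad\text{for large }t\,.
\]

Let $\vartheta:=c_0\,\bar g/4$, $\ell:=(2/\vartheta)\log(1/\lb)$ and $\eta':=\min(1,\eta/(2\kappa))$, and let $\w$ be within distance $\lb^{\eta'}$ of $\w_*$. We have $\min_{|t|\le\ell}g(t)=\lb^{o(1)}$. So, for small $\lb$, $y$ is a subsolution of \eqref{eq:fam}$^\lb_\w$ on $[-\ell,\ell]$, and
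\[
 \int_{-\ell}^0\mh_x(\wt,y(t),\lb)\,dt\ge\vartheta\ell\,,\qquad
 \int_0^\ell\mh_x(\wt,y(t),\lb)\,dt\le-\vartheta\ell\,.
\]
By comparison, either $\ma_\lb(\wt)\ge y(t)$ on $[0,\ell]$, or $\ma_\lb(\wt)\le y(t)$ on $[-\ell,0]$. Since $\mh_x$ decreases with $x$, one of these two intervals, say $J$, satisfies
\[
 2\log\frac1\lb\le\Big|\int_J\mh_x(\wt,\ma_\lb(\wt),\lb)\,dt\Big|
 \le\log\frac C\lb+C_0\int_J\mg_\lb(\wt)\,dt\,.
\]
The second inequality comes from \eqref{eq:id1} and $c\lb\le\mg_\lb\le1$. Hence $\int_{-\ell}^\ell\mg_\lb(\wt)\,dt\ge1$ for small $\lb$. By \ref{f3}, every orbit segment of duration $\lb^{-\eta/2}$ contains such a point $\w$. Since $\lb^{-\eta/2}+2\ell\le\lb^{-\eta}$ for small $\lb$, the proof is complete.
\end{proof}

\begin{teor}\label{th:one}
Assume \ref{s1}--\ref{s4}, that $\nu$ is Diophantine, and that the bifurcation is nonsmooth. Then, for each $\eta>0$ there exists $C_\eta$ such that $c\lb\le\Delta(\lb)\le C_\eta\,\lb^{1-\eta}$. In particular, $\lim_{\lb\downarrow0}\log\Delta(\lb)/\log\lb=1$.
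\end{teor}
\begin{proof}
The lower bound is in Proposition \ref{prop:basic}(i). We define
\[
 S(\w):=\int_{-\infty}^0\exp\Big(-\frac{c_0}4\int_t^0\mg_\lb(\ws)\,ds\Big)\,dt\,.
\]
Then $S'=1-c_0\,\mg_\lb S/4$, and Proposition \ref{prop:gate} gives $\n S\le C\lb^{-\eta}$ for small $\lb$. Let $\ep:=1/(2\n S)$ and $s:=3/4-\ep S\in[1/4,3/4]$. We have
\[
 s'\le-\ep+\frac{c_0}8\,\mg_\lb\le-\ep+c_0\,\mg_\lb\,s\,(1-s)\,.
\]
By \eqref{eq:id2}, $y:=\mr_\lb+s\,\mg_\lb$ satisfies $\mh(\w,y,0)-y'\ge\ep\,\Delta(\lb)-C\lb$. By Proposition \ref{prop:crit}, the right-hand side cannot be positive. So, $\Delta(\lb)\le2C\lb\n S$.
\end{proof}

\section{Critical slowing down in the case of two frequencies}\label{sec:5}
This section shows that, for $d=2$, the uniform conditions of Theorem \ref{th:main} can be replaced by a condition on the Lyapunov exponent. Proposition \ref{prop:sobolev} extracts one integrable derivative from the square root law. Theorem \ref{th:two} then verifies the hypotheses of Proposition \ref{prop:criterion}. The weighted estimate \eqref{eq:energy} below is an analogue of the $L^2$ estimates of Evans and Gomes \cite{evgo} in weak KAM theory.

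\begin{prop}\label{prop:sobolev}
Let $d\ge2$. Assume \ref{s1}--\ref{s3} and $\liminf_{\lb\downarrow0}|L(\lb)|/\sqrt\lb<\infty$. Then $\int\mg_\lb\,dm\le C\sqrt\lb$ for all $\lb\in(0,\lb_1]$, and the first order distributional derivatives of $\ma_0$ belong to $L^1(\W)$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:basic}(iv), there exists $\lb_n\downarrow0$ such that $w_n:=\log(\mg_{\lb_n}/\sqrt{\lb_n})$ satisfies $\int(e^{w_n}+e^{-w_n})\,dm\le C$. In particular, $\ma_0=\mr_0$ almost everywhere. Passing to a subsequence, $w_n$ converges weakly in $L^2$ to a map $v$, and $e^{\pm v}\in L^1$ by convexity. Let $\beta:=\mh_x(\cdot,\ma_0,0)$. Since $w_n'=\mh[\mr_{\lb_n},\ma_{\lb_n}]\to\beta$ in $L^2$, for almost every $\w$ we have
\[
 v(\wt)=v(\w)+\int_0^t\beta(\ws)\,ds\quad\text{for almost every }t\,.
\]
Along such an orbit, we identify $v$ with the right-hand side.

We now take any $\lb\in(0,\lb_1]$. The positive map $y:=\ma_\lb-\ma_0$ satisfies
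\begin{equation}\label{eq:ric}
 y'\le\beta\,y-c_0\,y^2+C\lb\,,
\end{equation}
and so $(ye^{-v})'\le e^{-v}(C\lb-c_0y^2)$. Integrating over $[0,T]$ and using Birkhoff's theorem, we get $\int y^2e^{-v}\,dm\le C\lb$. The map $y:=\ma_0-\mr_\lb$ satisfies $y'\ge\beta y+c_0y^2-C\lb$, and integration over $[-T,0]$ gives the same bound. Hence $\int\mg_\lb^2e^{-v}\,dm\le C\lb$. By the Cauchy--Schwarz inequality and \eqref{eq:means},
\begin{equation}\label{eq:ui}
 \int_E\mg_\lb\,dm\le C\sqrt\lb\,\Big(\int_Ee^v\,dm\Big)^{1/2}\qquad\text{and}\qquad
 \int\frac{dm}{\mg_\lb}\le\frac C{\sqrt\lb}
\end{equation}
for every Borel set $E\subseteq\W$. This includes the first assertion.

Let $W(\w):=\int_0^\infty\exp\big(\int_0^t\mh_x(\ws,\ma_\lb(\ws),\lb)\,ds\big)\,dt$. Then $W'=-1-\mh_x(\ma_\lb)\,W$, and \eqref{eq:id1} shows that $1/C_0\le\mg_\lb W\le1/c_0$. Let $\partial:=\partial_e$ for a unit vector $e$. Differentiating $\ma_\lb'=\mh(\w,\ma_\lb,\lb)$ twice, we obtain
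\[
 (W\,\partial^2\ma_\lb)'=-\partial^2\ma_\lb+W\big(\mh_{xx}\,(\partial\ma_\lb)^2+2\,(\partial\mh_x)\,\partial\ma_\lb+\partial^2\mh\big)\,,
\]
where $\partial\mh_x$ and $\partial^2\mh$ are partial derivatives in $\w$. The left-hand side and $\partial^2\ma_\lb$ have zero mean, and the last bracket is at most $C-c_0(\partial\ma_\lb)^2$. Therefore,
\begin{equation}\label{eq:energy}
 \int\frac{(\partial\ma_\lb)^2}{\mg_\lb}\,dm\le C\int\frac{dm}{\mg_\lb}\,.
\end{equation}
From \eqref{eq:ui}, \eqref{eq:energy} and the Cauchy--Schwarz inequality, $\int_E|\partial\ma_\lb|\,dm\le C\,(\int_Ee^v\,dm)^{1/4}$. So, the maps $\partial\ma_\lb$ are uniformly integrable. Since $\ma_\lb\to\ma_0$ in $L^1$, the Dunford--Pettis theorem gives $\partial\ma_0\in L^1$.
\end{proof}

Let $d=2$. After rescaling time, $\nu=(\alpha,1)$. Let $p_n/q_n$ be the convergents of $\alpha$. We consider the condition
\begin{equation}\label{eq:levy}
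 \sup_{n\ge1}\,q_n^{1/n}<\infty\,.
\end{equation}
It holds for almost every $\alpha$ (see \cite{khin}). It also holds if $\alpha$ is {\em badly approximable}, that is, if its partial quotients are bounded. Since $q_n\ge2^{(n-1)/2}$, \eqref{eq:levy} implies that $\nu$ is Diophantine. The Denjoy--Koksma inequality \cite[Chapter VI]{herm} states that, if $\varphi\colon\R/\Z\to\R$ has zero mean and bounded variation, then $|\sum_{i=0}^{q_n-1}\varphi(\theta+i\alpha)|\le\operatorname{Var}\varphi$ for all $\theta$.

\begin{teor}\label{th:two}
Assume \ref{s1}--\ref{s4}, $\nu=(\alpha,1)$ and \eqref{eq:levy}. The following assertions are equivalent.
\begin{itemize}[leftmargin=22pt]
\item[\rm(d)] The bifurcation is regular.
\item[\rm(e)] $\liminf_{\lb\downarrow0}|L(\lb)|/\sqrt\lb<\infty$.
\item[\rm(f)] $\liminf_{\lb\downarrow0}\Delta(\lb)/\sqrt\lb>0$.
\end{itemize}
If $\alpha$ is badly approximable, they are also equivalent to:
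\begin{itemize}[leftmargin=22pt]
\item[\rm(g)] \eqref{eq:fam}$^0$ has a continuous equilibrium whose restriction to some circle $\{\w_2=\text{\rm const}\}$ is absolutely continuous.
\end{itemize}
\end{teor}
\begin{proof}
By Theorem \ref{th:main}, (d) implies (f), and it obviously implies (g). Assume (f). By Theorem \ref{th:one}, the bifurcation is not nonsmooth, so that $\int\mg_0\,dm=0$. By \eqref{eq:means}, the derivative of $\int\mg_\lb\,dm$ is at most $C/\sqrt\lb$. Integration gives (e).

Assume (e). By Proposition \ref{prop:sobolev}, there is a circle $\Sigma=\{\w_2=\text{const}\}$ on which $\ma_0$ agrees almost everywhere with an absolutely continuous function. We choose $\w\in\Sigma$ such that they agree at $\w{\cdot}n$ for all $n\in\Z$. The closure of the orbit of $(\w,\ma_0(\w))$ is a compact invariant set with exactly one point over each point of $\Sigma$. So, it is the graph of a continuous equilibrium, and (g) holds.

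Assume now (g), for an equilibrium $\mb$ and a circle $\Sigma$, and let $\beta:=\mh_x(\cdot,\mb,0)$. Let us check hypothesis (1) of Proposition \ref{prop:criterion}. The map $\varphi(\w):=\int_0^1\beta(\wt)\,dt$ is a smooth function of $(\w,\mb(\w))$. So, it is absolutely continuous on $\Sigma$, and it has zero mean there by Proposition \ref{prop:crit}. Hence it is a limit, in total variation, of trigonometric polynomials with zero mean. For each of these, the Birkhoff sums of length $q_n$ tend to zero uniformly. By the Denjoy--Koksma inequality, the same is true for $\varphi$. That is, the maps
\[
 u_n(\w):=\int_0^{q_n}\beta(\wt)\,dt
\]
tend to zero uniformly on $\Sigma$. With $e_1:=(1,0)$, we have
\[
 u_n'=\beta(\cdot+(q_n\alpha-p_n)\,e_1)-\beta\,,
\]
which tends to zero uniformly on $\W$. So, $\n{u_n}\to0$. The numbers $\sigma_n:=q_{2n}\alpha-p_{2n}$ satisfy $\sigma_n\ge1/(2q_{2n+1})$ and $\sigma_{n+1}\le\sigma_n/2$. By \eqref{eq:levy}, they form a scale sequence, and (1) holds for $e_1$ with $v_n:=u_{2n}$. It also holds for $e=\nu/|\nu|$, with $\sigma_n:=2^{-n}|\nu|$ and $v_n(\w):=\int_0^{2^{-n}}\beta(\wt)\,dt$.

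If (e) holds, then hypothesis (2) is given by Proposition \ref{prop:sobolev}. So, $\mb$ is $C^\infty$, and Theorem \ref{th:main} yields (d).

It remains to obtain (2) from (g) when $\alpha$ is badly approximable. In this case, each positive integer $N$ is a sum of denominators $q_n\le N$, each of them used a bounded number of times. Since $\n{u_n}\to0$, it follows that $\int_0^t\beta(\ws)\,ds=o(\log|t|)$ uniformly in $\w$. So, for large $T$, this integral is bounded in absolute value by $\frac12\log T$ for $|t|\le T$. The map $y:=\ma_\lb-\mb$ satisfies \eqref{eq:ric}. Hence $z(t):=y(\wt)\exp(-\int_0^t\beta(\ws)\,ds)$ satisfies
\[
 z'\le C\lb\,T^{1/2}-c_0\,T^{-1/2}z^2\quad\text{on }[-T,0]\,.
\]
Comparison with the autonomous Riccati equation gives $y(\w)=z(0)\le C\,(\sqrt{\lb T}+T^{-1/2})$. The same argument on $[0,T]$ bounds $\mb-\mr_\lb$. Taking $T=\lb^{-1/2}$, we get $\n{\mg_\lb}=O(\lb^{1/4})$.
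\end{proof}

\begin{nota}
Under \eqref{eq:levy} there are therefore three mutually exclusive possibilities. In the regular case, $\Delta$ and $|L|$ are of order $\sqrt\lb$. In the nonsmooth case, $\Delta=\lb^{1+o(1)}$ and $L\not\to0$. In the remaining case there is no smooth torus, and $L\to0$ but $|L|/\sqrt\lb\to\infty$. We do not determine the rates in this last case. We also leave open whether (e) implies (d) for all Diophantine $\alpha$, or for $d\ge3$.
\end{nota}

\section{Applications beyond the concave case}\label{sec:6}
The properties in Theorems \ref{th:main}, \ref{th:one} and \ref{th:two} are preserved by smooth changes of the state variable depending on $\w$. In this section, such changes reduce three other types of equations to the concave case.

\subsection{Nondegenerate folds of arbitrary scalar equations}
The first result needs neither concavity, nor a parameter, nor an arithmetic condition.

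\begin{teor}\label{th:general}
Let $\mh\in C^\infty(\W\times\R,\R)$, and let $\mb$ be a continuous equilibrium of $x'=\mh(\wt,x)$. Assume that $\mh_x(\cdot,\mb)=v'$ for a continuous map $v$, and that $\int\mh_{xx}(\w,\mb(\w))\,e^{v(\w)}\,dm\ne0$. Then, $\mb\in C^\infty(\W,\R)$.
\end{teor}
\begin{proof}
Changing $x$ to $-x$ if necessary, we assume that the integral is negative. By \ref{f1}, there exists $u$ with $u'+\mh_{xx}(\mb)\,e^v<0$. So, $N:=u\,e^{-v}$ satisfies
\[
 N'+N\,\mh_x(\mb)+\mh_{xx}(\mb)<0\,.
\]
After mollification, we can assume that $N$ is $C^\infty$. In the variable $z:=\int_0^xe^{N(\w)\,\xi}\,d\xi$, the new field $\tilde\mh$ satisfies
\[
 \tilde\mh_z=N'x+N\,\mh+\mh_x\qquad\text{and}\qquad
 e^{Nx}\,\tilde\mh_{zz}=N'+N\,\mh_x+\mh_{xx}\,.
\]
Thus, replacing $v$ by $v+N\mb$, we can assume that $\mh_{xx}<0$ near the graph of $\mb$. Then $\mb\pm\ep e^v$ are strict superequilibria for small $\ep>0$, and so are close smooth approximations of them. An affine change takes these approximations to $0$ and $1$. Adding a small $\lb\ge0$ to the resulting field, we get a family satisfying \ref{s1}--\ref{s3} and (a). Theorem \ref{th:main} and the first point of Remark \ref{rm:main} complete the proof.
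\end{proof}

The nondegeneracy condition cannot be omitted. If $\nu$ is not Diophantine, there are equations $x'=f(\wt)$ with $f$ smooth whose equilibria are continuous but not $C^1$.

\subsection{D-concave equations}
We consider $x'=\mh(\wt,x)+\lb\,\mathfrak p(\wt)$, where $\mh$ and $\mathfrak p>0$ are $C^\infty$, under the hypotheses of \cite[Theorem 4.4]{dno}. For our base flow, they imply $\mh_{xxx}\le0$. That theorem provides an interval $(\lb_-,\lb^+)$ on which there are three continuous hyperbolic equilibria $\ml_\lb<\mm_\lb<\muk_\lb$, with $\ml_\lb$, $-\mm_\lb$ and $\muk_\lb$ strictly increasing in $\lb$. Moreover, $\min(\muk_\lb-\mm_\lb)\to0$ as $\lb\downarrow\lb_-$, and $\min(\mm_\lb-\ml_\lb)\to0$ as $\lb\uparrow\lb^+$.

\begin{teor}\label{th:dconc}
Theorems {\rm\ref{th:main}}, {\rm\ref{th:one}} and {\rm\ref{th:two}} hold for each of these two collisions, with $\lb$ replaced by the distance to the bifurcation value, and for the orbits lying between the colliding equilibria.
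\end{teor}
\begin{proof}
By symmetry, it is enough to consider $\lb_-$. We fix $\lb_2\in(\lb_-,\lb^+)$. The three equilibria for $\lb_2$ are $C^\infty$, because they are hyperbolic. For $\lb<\lb_2$, the variable $y:=x-\ml_{\lb_2}$ satisfies an equation $y'=f(\wt,y,\lb)$ with $f(\w,0,\lb)<0$ and $f_{yyy}\le0$. For $y>0$, the variable $z:=-1/y$ satisfies $z'=f/y^2$. The second derivative of this field with respect to $z$ is
\[
 y^2f_{yy}-2\,y\,f_y+2f=2f(\w,0,\lb)+\int_0^y\xi^2f_{yyy}(\w,\xi,\lb)\,d\xi<0\,.
\]
In addition, $\mm_{\lb_2}$ and $\muk_{\lb_2}$ are strict superequilibria which enclose the colliding pair. An affine change of $z$ takes them to $0$ and $1$. Then \ref{s1}--\ref{s4} hold for the parameter $\lb-\lb_-$.
\end{proof}

An example is the tunnel diode circuit of \cite[Section 4.1]{dno}, with constant capacitance and source $\sin t+\sin(\sqrt2\,t)$. Since $\sqrt2$ is badly approximable, all the conditions (a)--(g) are equivalent at each of its two bifurcation values.

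\subsection{Edges of spectral gaps}
Let $V\in C^\infty(\W,\R)$, and consider
\begin{equation}\label{eq:schr}
 -u''+V(\wt)\,u=E\,u\,.
\end{equation}
By Johnson's theorem \cite{john}, $E$ lies outside the spectrum of the associated operators on $L^2(\R)$ if and only if \eqref{eq:schr} has an exponential dichotomy over $\W$. Let $E_0$ be a finite endpoint of a spectral gap, possibly the unbounded one. For $E$ in this gap, let $\gamma(E)>0$ be the Lyapunov exponent, and let $\delta(E)$ be the minimal angle between the stable and unstable bundles. A {\em smooth Bloch wave\/} is a nonzero $\Phi\in C^\infty(\R^d/2\Z^d,\R)$ such that $t\mapsto\Phi(\w+t\nu)$ solves \eqref{eq:schr} for every $\w$.

\begin{teor}\label{th:schr}
Let $\nu$ be Diophantine, and let $E\to E_0$ within the gap.
\begin{itemize}[leftmargin=24pt]
\item[\rm(i)] There is a smooth Bloch wave at $E_0$ if and only if, for $E=E_0$ and some $\w$, there is a real solution such that $u^2+(u')^2$ is bounded and bounded away from zero on $[0,\infty)$.
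\item[\rm(ii)] If $\nu=(\alpha,1)$ and \eqref{eq:levy} holds, then there is a smooth Bloch wave at $E_0$ if and only if $\liminf\gamma(E)/\sqrt{|E-E_0|}<\infty$.
\item[\rm(iii)] If $\gamma(E)\not\to0$, then $\delta(E)=|E-E_0|^{1+o(1)}$.
\end{itemize}
\end{teor}
\begin{proof}
We write $E=E_0-\lb$, and assume that the gap corresponds to $\lb>0$. In the other case, we change the signs of $\lb$ and of the angle $x$ defined below. We fix $k>0$ with $k\n{V-E_0}<1$, and define $x\in\R/\pi\Z$ by $\tan x=(1+k\lb)\,u'/u$. Then
\[
 x'=(1+k\lb)\,(V-E_0+\lb)\cos^2x-(1+k\lb)^{-1}\sin^2x\,.
\]
The derivative of this field with respect to $\lb$ at $\lb=0$ is $(1+k(V-E_0))\cos^2x+k\sin^2x>0$. For small $\lb>0$, the unstable and stable bundles give smooth hyperbolic equilibria $\ma_\lb$ and $\mr_\lb$. By the monotonicity of the field, the positively oriented arc from $\mr_\lb$ to $\ma_\lb$ grows with $\lb$ at both ends.

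We fix small values $0<\lb_1<\lb_2<\lb_3$, and take the projective coordinate $z$ which sends $\mr_{\lb_3}$, $\mr_{\lb_2}$ and $\ma_{\lb_2}$ to $\infty$, $0$ and $1$. For $\lb\in[0,\lb_1]$ we obtain a Riccati equation. It crosses these three graphs in the negative direction. Hence its leading coefficient is negative, and \ref{s1} and \ref{s2} hold. The limit of $\ma_\lb$ gives \ref{s3}. If \ref{s4} failed, then $\mr_0$ and $\ma_0$ would be uniformly separated and hence hyperbolic, giving an exponential dichotomy at $E_0$. So, \ref{s4} holds. For $\lb=0$, the field is negative on the whole arc complementary to $(0,1)$, and so every solution eventually stays in $[0,1]$.

The derivative of the angular flow along a solution $U=(u,u')$ is, up to bounded factors, $|U(0)|^2/|U(t)|^2$. Therefore $L(\lb)=-2\gamma(E)$, and the condition in (i) is (a). In addition, $\delta(E)$ is comparable to $\Delta(\lb)$. A smooth Bloch wave defines a smooth invariant direction, and hence (a) holds. Conversely, if (a) holds, then Theorem \ref{th:main} provides a smooth invariant line bundle. It is spanned by a smooth unit vector field on $\R^d/2\Z^d$. The logarithmic growth rate of the solutions along it is smooth and has zero mean, so that \ref{f3} yields a smooth Bloch wave. This proves (i). Assertions (ii) and (iii) now follow from Theorems \ref{th:two} and \ref{th:one}.
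\end{proof}

\end{document}
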